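\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\E}{{\mathbb E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seq}{\subseteq}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{An $\widetilde{O}\big((n/\eps)^{2/3}+\sqrt{n}/\eps\big)$ Queries Adaptive Tester\\
for Unateness, and a Matching Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

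\begin{document}

\maketitle

\begin{abstract}
We determine the query complexity of testing unateness of a function
$f:\cube\to\{0,1\}$, in terms of both $n$ and the proximity parameter $\eps$,
up to a factor of $O(\log n)$. We give an adaptive tester with one-sided error that makes
$O\big(((n/\eps)^{2/3}+\sqrt n/\eps)\log n\big)$ queries, and we show that for
$2^{-\sqrt n/2}\leq\eps\leq\eps_0$ every tester needs
$\Omega\big((n/\eps)^{2/3}+\sqrt n/\eps\big)$ queries.
The same method tests monotonicity with $O(\sqrt n\log(n)/\eps)$ adaptive queries.
\end{abstract}

\section{Introduction}\label{sec:intro}

A function $f:\cube\to\{0,1\}$ is \emph{unate} if it can be made monotone by negating
some of its variables. A tester for unateness has query access to $f$, and has to tell
unate functions from functions that are $\eps$-far from unate. This paper gives upper and
lower bounds on the number of queries that are within a factor of $O(\log n)$ of each other.

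The problem is due to Goldreich et al.~\cite{GGLRS}, who solved it with $O(n^{1.5}/\eps)$
queries. Khot and Shinkar~\cite{KS16} gave an adaptive tester with $O(n\log(n)/\eps)$
queries, and Baleshzar et al.~\cite{BCPRS} improved this to $O(n/\eps)$.
Chen, Waingarten and Xie~\cite{CWX17b} obtained the first bound that is sublinear in $n$,
namely $\widetilde O(n^{3/4}/\eps^2)$, and Chen and Waingarten~\cite{CW19} reduced it to
$\widetilde O(n^{2/3}/\eps^2)$. To our knowledge, the best upper bound so far was therefore
\[
   \min\big\{O(n/\eps),\ \widetilde O(n^{2/3}/\eps^2)\big\}.
\]
The best lower bound for adaptive testers was $\Omega(n^{2/3}/\log^3 n)$, for a constant
$\eps$~\cite{CWX17a}. A lower bound of $\Omega(\sqrt n/\eps)$ was known for non-adaptive
testers with one-sided error~\cite{BMPR}.

The situation for monotonicity is similar. The known testers make $O(n/\eps)$
queries~\cite{GGLRS} and $\widetilde O(\sqrt n/\eps^2)$ queries~\cite{KMS}, and the
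exponent $1/2$ is optimal even for adaptive testers~\cite{CCCPS}. The sublinear testers
above rest on the directed isoperimetric inequality of Khot, Minzer and Safra, and so does
ours. We use it in the sharp form proved by Pallavoor, Raskhodnikova and Waingarten
(see also \cite[Theorem~1.2]{BKR}).

\begin{theorem}[Robust directed Talagrand inequality~\cite{KMS,PRW}]\label{thm:KMS}
There is a constant $c_0\in(0,1]$ with the following property. Let $f:\cube\to\{0,1\}$ be
$\eps$-far from monotone. Assign each edge of the hypercube on which $f$ decreases to one of
its two endpoints, arbitrarily, and let $\deg(x)$ be the number of edges assigned to $x$.
Then $\E_x\big[\sqrt{\deg(x)}\big]\geq c_0\eps$.
\end{theorem}

We remark on where the factor $1/\eps^2$ in the earlier bounds comes from. These testers
detect an edge when both of its endpoints are \emph{persistent}, meaning that flipping a
random set of coordinates of a prescribed size is unlikely to change the value of $f$.
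The relevant edges may cover only an $\eps$ fraction of the cube. The sets are therefore
taken so small that all but $O(\eps)$ of the points are persistent, which costs a second
factor of $1/\eps$. Our tester lets each sampled point choose its own set size.

\subsection{Our results}\label{sec:results}

Our main theorem is the following.

\begin{theorem}\label{thm:upper}
For all $n\geq2$ and $\eps\in(0,1)$ there is an adaptive tester that makes
\[
   O\Big(\Big(\big(n/\eps\big)^{2/3}+\sqrt n/\eps\Big)\log n\Big)
\]
queries to $f:\cube\to\{0,1\}$, never rejects a unate function, and rejects every function
that is $\eps$-far from unate with probability at least $0.9$.
\end{theorem}

The first term dominates for $\eps\geq1/\sqrt n$, and the second for $\eps\leq1/\sqrt n$.
For example, at $\eps=n^{-1/3}$ the bound drops from $n^{4/3}$ to $n^{8/9}\log n$.
Both terms are necessary.

\begin{theorem}\label{thm:lower}
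There is a constant $\eps_0>0$ such that for all sufficiently large $n$ and all
$2^{-\sqrt n/2}\leq\eps\leq\eps_0$, every tester for unateness makes
$\Omega\big((n/\eps)^{2/3}+\sqrt n/\eps\big)$ queries. This holds even for adaptive testers
that may err with probability $1/3$ on both sides.
\end{theorem}

For constant $\eps$ the complexity is thus between $\Omega(n^{2/3})$ and $O(n^{2/3}\log n)$.
We do not know how to close the remaining factor of $\log n$. Some lower limit on $\eps$ is
needed in Theorem~\ref{thm:lower}, because $2^n$ queries always suffice. For
$\eps<2^{-\sqrt n/2}$ the bound of Theorem~\ref{thm:upper} is
$O(\eps^{-1}\log(1/\eps)\log\log(1/\eps))$.

A part of our tester also improves both of the known bounds for monotonicity.

\begin{theorem}\label{thm:mono}
Monotonicity of $f:\cube\to\{0,1\}$ can be tested adaptively, with one-sided error,
using $O(\sqrt n\log(n)/\eps)$ queries.
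\end{theorem}

The tester looks for an increasing edge and a decreasing edge in the same coordinate.
Its main component is a subroutine that gets a set $A$ of coordinates, picks a random
point $x$, and returns some of the edges at $x$ along $A$ on which $f$ changes. Its expected
cost is $O(\log n)$ times one plus the total influence of $A$. It finds \emph{every} such
edge with constant probability from at least one of the two endpoints, with no
persistence assumption. We run this subroutine in the loop of Khot and
Shinkar~\cite{KS16}, which discards a coordinate as soon as an edge along it is found, so
that the discarded coordinates pay for the influence term. To analyze the tester, we
dualize Theorem~\ref{thm:KMS} into a system of edge weights with an $\ell_2$ bound at every
point. This is the form that a second moment computation needs.

Several ideas come from earlier work. Searching inside random sets of about $\sqrt n$
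coordinates is from~\cite{CWX17b}. Pruning a larger random set and then applying the
birthday paradox is from~\cite{CW19}. Checking an edge by sampling another one in the same
coordinate is from~\cite{BCPRS}, and an adaptive search whose cost is governed by the total
influence appears in~\cite{CS19}. The functions in our lower bound are those
of~\cite{CWX17a}, which build on~\cite{BB16,Tal96}, except that only an $O(\eps)$ fraction
of the terms carry a literal. We give a different analysis of them, which loses no
logarithmic factor.

\section{Preliminaries}\label{sec:prelim}

The distance between two Boolean functions is the fraction of $\cube$ on which they differ.
A function is \emph{$\eps$-far} from a property if its distance from every function with the
property is at least $\eps$. Unless stated otherwise, a random point $x$ is uniform in
$\cube$. We write $x^R$ for $x$ with the coordinates in $R$ flipped, and $x^i$ for
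$x^{\{i\}}$. A \emph{random set of density $\rho$} contains each $i\in[n]$ independently
with probability $\rho$.

\begin{definition}
An \emph{$i$-edge} is a pair $\{x,x^i\}$, and $i$ is its \emph{coordinate}. The edge is
\emph{bichromatic} if $f(x)\neq f(x^i)$. A bichromatic $i$-edge has \emph{sign} $+$ if $f$
increases along it as $x_i$ goes from $0$ to $1$, and sign $-$ otherwise.
A \emph{violation} is a pair of edges with the same coordinate and opposite signs.
\end{definition}

A function is unate if and only if it has no violation.

\begin{definition}
Let $\theta_i^\sigma=\Pr_x[\{x,x^i\}\text{ has sign }\sigma]$, and let
$\theta_i=\theta_i^++\theta_i^-$ be the \emph{influence} of $i$. For $A\seq[n]$ let
$\Inf(A)=\sum_{i\in A}\theta_i$, and let $I=\Inf([n])$.
\end{definition}

\begin{definition}
A \emph{weighting} $w$ gives each edge a weight in $[0,1]$, and gives weight $0$ to the edges
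that are not bichromatic. We write $w_i(x)=w(\{x,x^i\})$. We let $w_i^\sigma(x)=w_i(x)$ if
$\{x,x^i\}$ has sign $\sigma$, and $w_i^\sigma(x)=0$ otherwise. The weighting is
\emph{admissible} if $\sum_i w_i(x)^2\leq1$ for every $x$. In this case also
$\sum_iw_i(x)\leq\sqrt n$ for every $x$.
\end{definition}

We need two standard facts. A version of the second appears in~\cite{KMS}.

\begin{proposition}\label{prop:basic}
Let $f:\cube\to\{0,1\}$.
\begin{enumerate}
\item For every $R\seq[n]$ we have $\Pr_x[f(x^R)\neq f(x)]\leq\Inf(R)$.
\item $\sum_i\min\{\theta_i^+,\theta_i^-\}\geq(I-\sqrt n)/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first item, flip the coordinates of $R$ one at a time, and note that each
intermediate point is uniform. For the second,
$\theta_i^+-\theta_i^-=\E[(2f(x)-1)(2x_i-1)]$. Bessel's inequality gives
$\sum_i(\theta_i^+-\theta_i^-)^2\leq1$, and so $\sum_i|\theta_i^+-\theta_i^-|\leq\sqrt n$.
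\end{proof}

We also use the inequality $\Pr[Z>0]\geq\E[Z]^2/\E[Z^2]$ for a random variable $Z\geq0$.

\section{Proof of Theorems~\ref{thm:upper} and~\ref{thm:mono}}\label{sec:upper}

Fix the parameters
\[
  L=\lceil\log_2n\rceil,\qquad \delta=c_0\eps/4,\qquad
  m=\Big\lceil\max\big\{(n/\delta)^{2/3},\ \sqrt n/\delta\big\}\Big\rceil,\qquad
  p=\min\{1,m/n\}.
\]
We first describe the subroutine \textsf{Find edges}. It pads the given set $A$ to size $2^L$
with dummy coordinates, whose flipping has no effect. It then probes $f$ around a random
point $x$ at each of $L$ scales, and records the finest scale $\lambda$ at which $f$ changed.
Finally it cuts $A$ into random blocks of the next finer scale, and searches all of them.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Procedure{Find edges}{$f,A$}
\State Pad $A$ with dummy coordinates to a set $A'$ of size $2^L$.
\State Pick $x\in\cube$ uniformly at random, and query $f(x)$.
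\State Order $A'$ at random. For $\ell\in[L]$, let $P_\ell$ be its first $2^{L-\ell}-1$ elements.
\State Let $\lambda$ be the largest $\ell$ with $f(x^{P_\ell})\neq f(x)$, or $0$ if there is none.
\State Order $A'$ at random again, independently. For $\ell\in[L]$, cut this order into
       $2^\ell$ intervals of equal size, the \emph{blocks of level $\ell$}.
       Call a block $B$ \emph{active} if $f(x^B)\neq f(x)$.
\State Query $f(x^B)$ for every block $B$ of level $\lambda+1$. Whenever a queried block of
       level less than $L$ is active, query its two halves as well.
\State Output $\{x,x^i\}$ for every queried active block $\{i\}$ of level $L$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

Note that $P_L=\emptyset$, so $\lambda+1\leq L$. Every edge in the output is bichromatic and
contains $x$, and its sign is known. The tester calls this subroutine through two loops.
Below, $C$ is a sufficiently large absolute constant.

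\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Procedure{Scan}{$f,\rho$}
\For{$t=1,\dots,m$}
\State Pick a random set $F$ of density $\rho$, and output the edges of \textsf{Find edges}$(f,F)$.
\EndFor
\EndProcedure
\Statex
\Procedure{Orient}{$f,S$}
\State $A\gets S$
\For{$t=1,\dots,m$}
\State Output the edges of \textsf{Find edges}$(f,A)$, and remove their coordinates from $A$.
\EndFor
\EndProcedure
\Statex
\Procedure{Unateness tester}{$f$}
\State Run each of the following trials $2^{18}$ times, cutting off each run after $Cm\log n$ queries.
\State \quad (a) Run \textsf{Scan}$(f,1/n)$, then \textsf{Orient}$(f,S)$ on the set $S$ of coordinates found.
\State \quad (b) Run \textsf{Scan}$(f,1/\sqrt n)$, then \textsf{Orient}$(f,S)$ on the set $S$ of coordinates found.
\State \quad (c) Pick a random set $S$ of density $p$, and run \textsf{Orient}$(f,S)$ twice, independently.
\State Reject if the edges found contain a violation, and accept otherwise.
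\EndProcedure
\end{algorithmic}
\end{algorithm}

The analysis consists of five claims. The first three describe the subroutines, and hold
for every $f$.

\begin{claim}\label{claim:find}
\textsf{Find edges}$(f,A)$ makes at most $L+3+4L\cdot\Inf(A)$ queries in expectation.
For every weighting $w$ and every $i\in A$, the expected weight of the $i$-edge that it
outputs (taken to be $0$ if there is none) is at least $\E[w_i]/4$.
\end{claim}

\begin{proof}
Each element of $A$ lies in $P_\ell$ with probability at most $2^{-\ell}$. By
Proposition~\ref{prop:basic}, $\Pr[f(x^{P_\ell})\neq f(x)]\leq2^{-\ell}\Inf(A)$, and hence
$\E[2^\lambda]\leq1+L\cdot\Inf(A)$. The blocks of each level partition $A'$, so by the same
proposition the expected number of active blocks is at most $\Inf(A)$ per level.
The number of queries is at most $1+L+2^{\lambda+1}$ plus twice the number of active blocks.
This proves the first statement.

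Now fix a bichromatic edge $e=\{u,v\}$ with coordinate $i\in A$. Let
$Q_1\supseteq\dots\supseteq Q_L$ be a uniformly random chain of subsets of
$A'\setminus\{i\}$ with $|Q_\ell|=2^{L-\ell}-1$. Let $\Lambda_u$ be the largest $\ell$ with
$f(u^{Q_\ell})\neq f(u)$, or $0$ if there is none. Define $\Lambda_v$ in the same way,
using $v$ and an independent chain.

Condition on $x=u$. With probability at least $1/2$ we have $i\notin P_1$. Given this, the
chain $(P_\ell)$ is distributed as $(Q_\ell)$, so $\lambda$ is distributed as $\Lambda_u$.
Write the block of level $\ell$ that contains $i$ as $\{i\}\cup Q'_\ell$. The chain
$(Q'_\ell)$ is distributed as $(Q_\ell)$, and is independent of $(P_\ell)$, so we may use it
to define $\Lambda_v$. Since
\[
   u^{\{i\}\cup Q'_\ell}=v^{Q'_\ell}\qquad\text{and}\qquad f(v)\neq f(u),
\]
this block is active for every $\ell>\Lambda_v$. Thus if $\lambda\geq\Lambda_v$, the search
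follows these blocks down to $\{i\}$ and outputs $e$. We conclude that
\[
   \Pr[e\text{ is output}\mid x=u]\geq\tfrac12\Pr[\Lambda_u\geq\Lambda_v],
\]
and symmetrically
$\Pr[e\text{ is output}\mid x=v]\geq\frac12\Pr[\Lambda_v\geq\Lambda_u]$.
The two right hand sides add up to at least $1/2$. Hence $e$ is output with probability at
least $2^{-n}/2=\Pr[x\in e]/4$. Multiply by $w(e)$ and sum over the $i$-edges.
\end{proof}

\begin{claim}\label{claim:orient}
\textsf{Orient}$(f,S)$ makes $O((m+|S|)\log n)$ queries in expectation. For every weighting
$w$ and every $i\in S$ with $\theta_i>0$, it outputs at most one $i$-edge, and the expected
weight of this edge is at least $\frac18\min\{m,1/\theta_i\}\cdot\E[w_i]$.
\end{claim}

\begin{proof}
Let $A_t$ be the set $A$ at the start of iteration $t$. Apply Claim~\ref{claim:find} with
weight $1$ on all bichromatic edges. It shows that, given $A_t$, iteration $t$ removes at least
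$\Inf(A_t)/4$ coordinates in expectation. At most $|S|$ coordinates are ever removed, so
$\sum_t\E[\Inf(A_t)]\leq4|S|$. The expected number of queries is therefore at most
$(L+3)m+16L|S|$.

The coordinate $i$ can be removed only in an iteration whose random point lies on a
bichromatic $i$-edge. Hence $\Pr[i\in A_t]\geq(1-\theta_i)^{t-1}$. By
Claim~\ref{claim:find}, the expected weight is at least
\[
  \frac{\E[w_i]}4\sum_{t=1}^m(1-\theta_i)^{t-1}
  \geq\frac{\E[w_i]}4\cdot\frac{1-e^{-m\theta_i}}{\theta_i}
  \geq\frac{\E[w_i]}8\min\{m,1/\theta_i\}.\qedhere
\]
\end{proof}

\begin{claim}\label{claim:scan}
In expectation, \textsf{Scan}$(f,\rho)$ makes $O(m(1+\rho I)\log n)$ queries and outputs at
most $m\rho I$ edges. Suppose that $w$ is a weighting with $\sum_iw_i(x)\leq1/\rho$ for
every $x$, and that $\beta=\sum_i\E[w_i]$ satisfies $m\rho\beta\geq1$. Then with probability
at least $1/33$, \textsf{Scan}$(f,\rho)$ outputs an edge of positive weight.
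\end{claim}

\begin{proof}
The first statement follows from Claim~\ref{claim:find} and $\E[\Inf(F)]=\rho I$.
Let $Z$ be the total weight of the edges output in one iteration. By
Claim~\ref{claim:find}, $\E[Z]\geq\rho\beta/4$. Also $Z\leq\sum_{i\in F}w_i(x)$, where $x$
is the random point of the iteration, which is independent of $F$. Hence
\[
  \E[Z^2]\leq\E_x\Big[\rho^2\Big(\sum_iw_i(x)\Big)^2+\rho\sum_iw_i(x)^2\Big]\leq2\rho\beta .
\]
So $\Pr[Z>0]\geq\rho\beta/32$, and one of the $m$ independent iterations succeeds with
probability at least $1-e^{-1/32}\geq1/33$.
\end{proof}

The next claim is the only place where Theorem~\ref{thm:KMS} is used.

\begin{claim}\label{claim:weights}
If $f$ is $\eps$-far from unate, then there is an admissible weighting $w$ such that
$\E[w_i^+]=\E[w_i^-]$ for every $i$, and $\sum_i\E[w_i^-]\geq2\delta$.
If $f$ is $\eps$-far from monotone, then there is an admissible weighting $w$ with
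$\sum_i\E[w_i^-]\geq2\delta$.
\end{claim}

\begin{proof}
Let $f$ be $\eps$-far from unate, and let $E_i^\sigma$ be the set of $i$-edges of sign
$\sigma$. Consider the following zero-sum game. The first player picks a number
$a(x,e)\geq0$ for every bichromatic edge $e$ and endpoint $x\in e$, subject to
$\sum_{e\ni x}a(x,e)^2\leq1$ for every $x$. The second player picks a sign $\sigma_i$ for
every $i$, and one endpoint $x_e$ of every $e\in\bigcup_iE_i^{\sigma_i}$. The payoff to the
first player is $\sum_ea(x_e,e)$, summed over these edges.

Fix a mixed strategy of the second player. For each $i$, let $\tau_i$ be a sign that is
picked with probability at least $1/2$. Every edge $e\in\bigcup_iE_i^{\tau_i}$ has an
endpoint that is picked as $x_e$ with probability at least $1/4$. Assign $e$ to such an
endpoint, and let $\deg(x)$ count the edges assigned to $x$. If we negate the variables $i$
with $\tau_i=+$, then $f$ becomes a function that is $\eps$-far from monotone, and
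$\bigcup_iE_i^{\tau_i}$ becomes its set of decreasing edges. By Theorem~\ref{thm:KMS},
$\sum_x\sqrt{\deg(x)}\geq c_0\eps2^n$. Let the first player put
$a(x,e)=1/\sqrt{\deg(x)}$ if $e$ is assigned to $x$, and $a(x,e)=0$ otherwise.
The expected payoff is at least $\frac14\sum_x\sqrt{\deg(x)}\geq\delta2^n$.

The strategies of the first player form a compact convex set, on which the payoff is
linear. By the minimax theorem, a single $a$ has payoff at least $\delta2^n$ against every
strategy of the second player. Define $w(e)=\min_{x\in e}a(x,e)$. Then $w$ is admissible, and
\[
   \sum_i\ \min_{\sigma}\sum_{e\in E_i^\sigma}w(e)\geq\delta2^n .
\]
For each $i$, scale down the weights of the sign with the larger total until the two totals
are equal. Since $\E[w_i^\sigma]=2\cdot2^{-n}\sum_{e\in E_i^\sigma}w(e)$, the first statement
follows. For the second, play the same game with all signs fixed to $-$, and omit the scaling.
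\end{proof}

Call a coordinate $i$ \emph{light} if $\theta_i\leq1/m$, and \emph{heavy} otherwise.
Trial (c) handles the case in which much of the weight is on light coordinates.

\begin{claim}\label{claim:light}
Let $w$ be an admissible weighting with $\E[w_i^+]=\E[w_i^-]=g_i$ for all $i$. Let $J$ be the
set of light coordinates with $g_i>0$, and suppose that $\gamma=\sum_{i\in J}g_i\geq\delta$.
Then trial (c), run without the cutoff, finds a violation with probability at least $2^{-15}$.
\end{claim}

\begin{proof}
All sums over $i$ and $j$ in this proof range over $J$. Let $\xi_i$ be the indicator of
$i\in S$. Let $Y_i^+$ be the weight of the $i$-edge of sign $+$ output by the first run of
\textsf{Orient}, and let $Y_i^-$ be the weight of the $i$-edge of sign $-$ output by the
second run. Each of them is $0$ if there is no such edge. Define
\[
   Z=\sum_i Y_i^+Y_i^-/g_i .
\]
If $Z>0$, then a violation is found. Given $S$, the two runs are independent, and by
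Claim~\ref{claim:orient} we have $\E[Y_i^\pm\mid S]\geq mg_i/8$ for $i\in S\cap J$. Hence
\begin{equation}\label{eq:first}
   \E[Z]\geq pm^2\gamma/64 .
\end{equation}

Let $x_1,\dots,x_m$ and $y_1,\dots,y_m$ be the random points of the two runs. They are
uniform, and independent of each other and of $S$. Every edge in the output contains the
random point of its iteration, so
\[
   Z\leq\sum_i\frac{\xi_iU_i^+U_i^-}{g_i},\qquad\text{where}\quad
   U_i^+=\sum_tw_i^+(x_t),\quad U_i^-=\sum_tw_i^-(y_t).
\]
Put $\kappa_{ij}^\sigma=\E[w_i^\sigma w_j^\sigma]$. Then
$\E[U_i^\sigma U_j^\sigma]\leq m^2g_ig_j+m\kappa_{ij}^\sigma$, and therefore
\[
   \E[Z^2]\leq p^2\sum_{i,j}b_{ij}+p\sum_ib_{ii},\qquad\text{where}\quad
   b_{ij}=m^4g_ig_j+m^3(\kappa_{ij}^++\kappa_{ij}^-)
          +m^2\,\frac{\kappa_{ij}^+\kappa_{ij}^-}{g_ig_j}.
\]
We bound these sums using admissibility. First,
$\sum_{i,j}\kappa_{ij}^\sigma=\E[(\sum_iw_i^\sigma)^2]\leq\sqrt n\,\gamma$.
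Second, $w_i^\sigma/g_i$ is a probability density on the cube, so by Jensen's inequality
\[
   \sum_j\Big(\frac{\kappa_{ij}^\sigma}{g_i}\Big)^2
   \leq\E\Big[\frac{w_i^\sigma}{g_i}\sum_j(w_j^\sigma)^2\Big]\leq1
   \qquad\text{for every }i.
\]
By the Cauchy--Schwarz inequality and the symmetry of $\kappa^-$, this gives
$\sum_{i,j}(\kappa_{ij}^+/g_i)(\kappa_{ij}^-/g_j)\leq n$.
Third, $\kappa_{ii}^\sigma\leq g_i$ and $mg_i\leq m\theta_i\leq1$, so
$b_{ii}\leq3m^3g_i+m^2$. Altogether,
\[
   \frac{\E[Z^2]}{(pm^2\gamma)^2}\leq
   1+\frac{2\sqrt n}{m\gamma}+\frac{n}{m^2\gamma^2}+\frac{3}{pm\gamma}+\frac{n}{pm^2\gamma^2}.
\]
By the choice of $m$ we have $m\gamma\geq\sqrt n$, $m^3\gamma^2\geq n^2$ and $m\geq\sqrt n$.
It follows that $pm^2\gamma^2\geq n$, and that $p\geq1/\sqrt n$, whence $pm\gamma\geq1$.
So the right hand side is at most $8$. Together with~\eqref{eq:first} this gives
$\Pr[Z>0]\geq1/(8\cdot64^2)=2^{-15}$.
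\end{proof}

We can now prove the two upper bounds.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The tester rejects only if it has seen a violation, and it makes $O(m\log n)$ queries, as
required. Let $f$ be $\eps$-far from unate. It suffices to show that one of the three trials,
run without the cutoff, makes $O(m\log n)$ queries in expectation and finds a violation with
probability at least $2^{-15}$. Indeed, for large $C$ Markov's inequality then shows that this
trial succeeds with probability at least $2^{-16}$ despite the cutoff. All of its $2^{18}$
runs then fail with probability at most $e^{-4}<0.1$.

For each $i$, fix a \emph{minority sign} $\sigma_i$ with $\theta_i^{\sigma_i}\leq\theta_i/2$.
Call an edge \emph{good} if its coordinate $i$ is heavy and its sign is $\sigma_i$.
Suppose that in trial (a) or (b) the call to \textsf{Scan} outputs a good edge, with
coordinate $i$. Apply Claim~\ref{claim:orient} with weight $1$ on the $i$-edges of the
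opposite sign. It shows that \textsf{Orient} completes a violation with probability at least
$\frac18\cdot\frac1{\theta_i}\cdot\frac{\theta_i}2=\frac1{16}$.
Moreover, by Claims~\ref{claim:orient} and~\ref{claim:scan}, the trial with density $\rho$ makes
$O(m(1+\rho I)\log n)$ queries in expectation. So this trial is as required whenever
$\rho I\leq5$ and some weighting supported on good edges satisfies the hypothesis of
Claim~\ref{claim:scan}.

Let $w$ be the weighting from Claim~\ref{claim:weights}, and let $g_i=\E[w_i^+]=\E[w_i^-]$.
Since $\sum_ig_i\geq2\delta$, one of the following cases occurs.

\emph{Case 1: $I\geq5\sqrt n$.} Give weight $1$ to all good edges, and take $\rho=1/n$.
The light coordinates have total influence at most $n/m\leq\sqrt n$. By
Proposition~\ref{prop:basic} we get $\beta\geq2\sqrt n-\sqrt n$, and so
$m\rho\beta\geq m/\sqrt n\geq1$. As $\rho I\leq1$, trial (a) is as required.

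\emph{Case 2: $I<5\sqrt n$ and $\sum_{i\text{ heavy}}g_i\geq\delta$.} Restrict $w$ to the good
edges, and take $\rho=1/\sqrt n$. By admissibility, the weights at each point add up to at most
$1/\rho$. Also $m\rho\beta\geq m\delta/\sqrt n\geq1$ and $\rho I\leq5$. So trial (b) is as required.

\emph{Case 3: $\sum_{i\text{ light}}g_i\geq\delta$.} By Claim~\ref{claim:light}, trial (c) finds
a violation with probability at least $2^{-15}$. Since $\E[|S|]\leq m$, by
Claim~\ref{claim:orient} it makes $O(m\log n)$ queries in expectation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Claim~\ref{claim:scan} holds for any value of $m$, and here we take $m=\lceil\sqrt n/\delta\rceil$.
Run \textsf{Scan}$(f,1/n)$ and \textsf{Scan}$(f,1/\sqrt n)$ a large constant number of times,
cutting off each run after $Cm\log n$ queries. Reject if an edge of sign $-$ is found.

Let $f$ be $\eps$-far from monotone. If $I\geq5\sqrt n$, then $\sum_i\theta_i^-\geq2\sqrt n$
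by Proposition~\ref{prop:basic}, and Claim~\ref{claim:scan} applies with $\rho=1/n$ and weight
$1$ on the edges of sign $-$. Otherwise it applies with $\rho=1/\sqrt n$ and the weighting of
Claim~\ref{claim:weights}, restricted to the edges of sign $-$. In both cases $\rho I\leq5$,
so by Markov's inequality each run with this $\rho$ rejects with probability at least $1/66$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We assume that $n$ is even. For odd $n$ one adds an irrelevant coordinate, which does not change
the distance to unateness, and the estimates below are unaffected. All $o(1)$ terms are for
$n\to\infty$, uniformly in $\eps$. Let
\[
   h=n/2,\qquad d=\lceil\sqrt h\rceil,\qquad K=2^d,\qquad \eta=8\eps/\mu_0,\qquad \eps_0=\mu_0/32,
\]
where $\mu_0\in(0,1)$ is an absolute constant specified in Claim~\ref{claim:far}.
Thus $\eps\leq\eta\leq1/4$.

We define two distributions $\Dyes$ and $\Dno$ on functions. Both start from a random
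\emph{frame}, which consists of a uniform $h$-element set $M\seq[n]$, a uniform string
$r\in\{0,1\}^M$, and independent uniform $d$-element sets $T_1,\dots,T_K\seq M$, called
\emph{terms}. Let $N=[n]\setminus M$. For a point $x$, let $X(x)=\{j\in M:x_j\neq r_j\}$.
We say that $x$ is \emph{low} if $|X(x)|\leq h/2+\sqrt h$, and that $x$ \emph{satisfies}
$T_t$ if $T_t\seq X(x)$. The \emph{cell} $C_t$ is the set of low points that satisfy $T_t$ and
no other term.

Each $t\in[K]$ independently gets a \emph{label}. With probability $1-\eta$ the label is a
uniformly random constant, $0$ or $1$. With probability $\eta$ it is a literal on a uniformly random
coordinate $j\in N$, which is $x_j$ if its sign is $+1$, and $1-x_j$ if its sign is $-1$.
The two distributions differ only in these signs.
\begin{itemize}
\item In $\Dyes$ we draw one uniform $s\in\{\pm1\}^N$, and all literals on $j$ get the sign $s_j$.
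\item In $\Dno$ each literal gets its own independent uniform sign.
\end{itemize}
The function $f$ equals $0$ on the low points that satisfy no term, equals the label of $t$ on
the cell $C_t$, and equals $1$ everywhere else.

\begin{claim}\label{claim:far}
Every $f$ in the support of $\Dyes$ is unate. For a suitable constant $\mu_0$, a function drawn from
$\Dno$ is $\eps$-far from unate with probability $1-o(1)$.
\end{claim}

\begin{proof}
Flipping $j\in N$ does not change $X(x)$, so under $\Dyes$ every bichromatic $j$-edge has
sign $s_j$. Now flip $j\in M$ so that $X(x)$ grows. A point of $C_t$ either stays in $C_t$ and
keeps its value, or moves to a point that is not low or satisfies two terms, where $f=1$.
A point that is not low or satisfies two terms remains so. All other points have value $0$.
Hence $f$ does not decrease, and the first statement follows.

Let $\mu$ be the fraction of points that lie in cells. At least $3/4$ of the points have
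$\big||X(x)|-h/2\big|\leq\sqrt h$. Such a point satisfies a given random term with probability
$2^{-d}(1\pm O(1/\sqrt h))^d=\Theta(1/K)$, and so it lies in a cell with probability
$\Omega(1)$. Thus $\E[\mu]\geq2\mu_0$ for an absolute constant $\mu_0>0$. Replacing one term
changes $\mu$ by at most $2/K$, so $\Var[\mu]\leq2/K$ by the Efron--Stein inequality.
Hence $\mu\geq\mu_0$ with probability $1-o(1)$.

Fix such a frame. For each of the $n$ literals, consider the total measure of the cells that get
this literal as their label under $\Dno$. Every cell has measure at most $1/K$, so this total has mean
$\eta\mu/n$ and variance at most $\eta\mu/(nK)$. By Chebyshev's inequality, all $n$ totals are at
least $\eta\mu/(2n)$, except with probability $4n^2/(K\eta\mu)$. This is $o(1)$, because
$K\eta\geq2^{\sqrt{n/2}-\sqrt n/2}$.

Suppose that this happens, and let $g$ be unate. For each $j\in N$ there is a sign that no
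$j$-edge has under $g$. The cells labeled by the literal on $j$ with this sign are disjoint unions
of $j$-edges, and $g$ differs from $f$ on an endpoint of each of these edges. So the distance
between $f$ and $g$ is at least $h\cdot\eta\mu/(4n)\geq\eta\mu_0/8=\eps$.
\end{proof}

Let $c>0$ be a small constant, let $n$ be large in terms of $c$, and put
\[
   q=\Big\lfloor c\cdot\max\big\{(n/\eps)^{2/3},\ \sqrt n/\eps\big\}\Big\rfloor .
\]
Then $q\geq\sqrt n\ln q$. The constants hidden in $O(\cdot)$ below do not depend on $c$.
Fix a deterministic decision tree that makes exactly $q$ queries to $f$. It has at most
$2^q$ leaves. At the end of its run, let $D_t\seq[n]$ be the set of coordinates on which the
queries that fell in $C_t$ do not all agree. We first show that these sets are small.

\begin{claim}\label{claim:spread}
Under $\Dno$ we have $\E\big[\sum_t|D_t|\big]=O(q^2)$.
\end{claim}

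\begin{proof}
Consider a leaf and a nonempty set $P\seq[q]$ of times. They determine a set of queries. Let $x$
be the first of these queries, and let $D$ be the set of coordinates on which they do not all agree.
Call $(M,r)$ \emph{typical} if for every leaf and every $P$,
\begin{equation}\label{eq:typical}
   |D|\geq64q\quad\Longrightarrow\quad|D\cap X(x)|\geq|D|/16 .
\end{equation}
Fix a leaf and a set $P$ with $|D|\geq64q$. By Hoeffding's inequality for sampling without replacement,
$|D\cap M|\geq|D|/4$ except with probability $e^{-|D|/8}$. Given such an $M$, at least a quarter
of $D\cap M$ lies in $X(x)$, except with probability $e^{-|D|/32}$ over $r$. By a union bound,
$(M,r)$ is typical except with probability $4^q\cdot2e^{-2q}=O(q^{-2})$. Fix a typical pair.

Let $P_t$ be the set of times at which the query is low, satisfies $T_t$, and satisfies at most one
other term. It contains all times at which the query is in $C_t$. Each time belongs to at most two
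of these sets, so $\sum_t|P_t|\leq2q$.

Now fix $t$, all labels, and all terms other than $T_t$. If a query is not low or satisfies two of
the other terms, then its answer is $1$. Otherwise its answer is determined by whether its time
belongs to $P_t$. So for each $P\seq[q]$, the event $P_t=P$ forces the run to a particular leaf,
and this leaf does not depend on $T_t$. Let $|P|=k\geq1$, define $x$ and $D$ from this leaf and $P$ as
above, and suppose that
\begin{equation}\label{eq:large}
   |D|\geq64q+24k\sqrt h\ln q .
\end{equation}
If $P_t=P$, then $x$ is low and $T_t\seq X(x)\setminus D$. By~\eqref{eq:typical}, the probability
of this over $T_t$ is at most
\[
   \Big(\frac{h/2+\sqrt h-|D|/16}{h}\Big)^d
   \leq\frac1K\exp\Big(\frac{2d}{\sqrt h}-\frac{d|D|}{8h}\Big)\leq\frac{e^4}{K}\,q^{-3k}.
\]
There are at most $q^k$ sets $P$ of size $k$. Summing over $P$ and $t$, we see that except with
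probability $O(q^{-2})$, no nonempty $P_t$ satisfies~\eqref{eq:large}. In that case
$|D_t|\leq64q+24|P_t|\sqrt h\ln q$ for all $t$. At most $q$ cells are visited, so
\[
   \sum_t|D_t|\leq64q^2+48q\sqrt h\ln q=O(q^2).
\]
Since $\sum_t|D_t|\leq qn$ always, the exceptional events add only $O(n/q)=O(q^2)$ to the expectation.
\end{proof}

A cell becomes \emph{exposed} when the queries in it have received both answers $0$ and $1$. The
\emph{transcript} of the run lists the answers, together with the label of each cell at the moment
that it becomes exposed. The tree itself sees only the answers. Let $B$ be the final number of exposed
cells. A \emph{repeat} occurs if the labels of two exposed cells are literals on the same coordinate.
Define
\[
   \Delta=\frac{\eta q}{n}\cdot\E_{\Dno}[B].
\]

\begin{claim}\label{claim:expose}
We have $\Delta=O(c^2)$, and under $\Dno$ a repeat occurs with probability at most $4\Delta$.
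\end{claim}

\begin{proof}
Condition on the frame and on the transcript so far, which determines the next query. This imposes
a separate condition on each label, so the labels remain independent. The first query in a cell cannot
expose it. Suppose that the next query falls in a visited cell that is not yet exposed, and let $D$
be the set of coordinates on which the earlier queries in this cell do not all agree. The labels that
are consistent with the answers are one constant, of prior probability $(1-\eta)/2\geq1/4$, and one
literal on each $j\in N\setminus D$, of prior probability $\eta/n$ each. So each of these literals has
conditional probability at most $4\eta/n$.

The query exposes the cell only if the label is one of these literals and its coordinate enters $D$
at this step. Summing over the steps, we get both
\[
   \E[B]\leq\frac{4\eta}n\cdot hq=2\eta q\qquad\text{and}\qquad
   \E[B]\leq\frac{4\eta}n\,\E\Big[\sum_t|D_t|\Big]=O(\eta q^2/n),
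\]
where the last equality is Claim~\ref{claim:spread}. Hence
$\Delta=O(\min\{\eps^2q^2/n,\ \eps^2q^3/n^2\})$, which is $O(c^2)$ by the choice of $q$.

Similarly, the conditional probability that the next query creates a repeat is at most $4\eta/n$
times the number of cells exposed so far. Summing over the $q$ steps gives the bound $4\Delta$.
\end{proof}

\begin{claim}\label{claim:ratio}
Fix a frame, and a transcript $\tau$ of positive probability under $\Dno$ that has $B$ exposed cells and
no repeat. Then, conditioned on the frame,
\[
   \frac{\Pr_{\Dyes}[\tau]}{\Pr_{\Dno}[\tau]}\geq1-\frac{6\eta qB}n-\frac{8\eta^2q}n .
\]
\end{claim}

\begin{proof}
Under $\Dno$, and also under $\Dyes$ conditioned on $s$, the probability of $\tau$ is a product over the
visited cells. An exposed cell whose literal has coordinate $j$ and sign $\sigma$ contributes
$\eta/n$ under $\Dno$, and $(\eta/n)(1+\sigma s_j)$ under $\Dyes$.

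Consider a visited cell $C_t$ that is not exposed. For $j\in N\setminus D_t$, let $\sigma_{t,j}$ be the
sign of the literal on $j$ that is consistent with the answers in $C_t$. Under $\Dno$ the cell contributes
$\alpha_t=(1-\eta)/2+(\eta/n)|N\setminus D_t|\geq1/4$. Under $\Dyes$ it contributes
$\alpha_t(1+z_t)$, where
\[
   z_t=\frac{\eta}{n\alpha_t}\sum_{j\in N\setminus D_t}\sigma_{t,j}s_j .
\]
This is a linear form in $s$ whose coefficients have absolute value at most $4\eta/n$. In particular,
$|z_t|\leq2\eta\leq1/2$.

The exposed cells involve $B$ distinct coordinates. So averaging over $s$ shows that the ratio in the
claim equals $\E[\prod_t(1+z_t)]$, where now $s$ is fixed to the exposed signs on these $B$ coordinates
and is uniform on the others. Under this distribution,
\[
   |\E[z_t]|\leq\frac{4\eta B}n\qquad\text{and}\qquad
   \E[z_t^2]=\E[z_t]^2+\Var[z_t]\leq\frac{2\eta B}n+\frac{8\eta^2}n .
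\]
By Jensen's inequality and the bound $\ln(1+z)\geq z-z^2$ for $|z|\leq1/2$,
\[
   \E\Big[\prod_t(1+z_t)\Big]\geq\exp\Big(\sum_t\E[z_t-z_t^2]\Big)
   \geq\exp\Big(-\frac{6\eta qB}n-\frac{8\eta^2q}n\Big).
\]
The claim follows from $e^{-y}\geq1-y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The frame has the same distribution under $\Dyes$ and $\Dno$. The total variation distance between the
two distributions of the pair (frame, transcript) is the expectation under $\Dno$ of
$\max\{0,\,1-\Pr_{\Dyes}[\tau]/\Pr_{\Dno}[\tau]\}$. By Claims~\ref{claim:expose}
and~\ref{claim:ratio}, it is at most
\[
   4\Delta+6\Delta+8\eta^2q/n=O(c^2)+O(n^{-1/3}),
\]
which is less than $1/4$ for a small enough $c$ and large $n$. Hence the acceptance probabilities of
the tree under $\Dyes$ and $\Dno$ differ by less than $1/4$. The same then holds for every randomized
algorithm that makes at most $q$ queries. On the other hand, by Claim~\ref{claim:far} the acceptance
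probabilities of a tester differ by at least $1/3-o(1)$. So every tester makes more than $q$ queries.
\end{proof}

\begin{thebibliography}{CCC{\etalchar{+}}25}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[BB16]{BB16}
A.~Belovs and E.~Blais.
A polynomial lower bound for testing monotonicity. In \emph{STOC}, 2016.

\bibitem[BCP+20]{BCPRS}
R.~Baleshzar, D.~Chakrabarty, R.~K.~S. Pallavoor, S.~Raskhodnikova, and C.~Seshadhri.
Optimal unateness testers for real-valued functions: Adaptivity helps.
\emph{Theory of Computing}, 16(3):1--36, 2020.

\bibitem[BKR20]{BKR}
H.~Black, I.~Kalemaj, and S.~Raskhodnikova.
Isoperimetric inequalities for real-valued functions with applications to monotonicity testing.
arXiv:2011.09441, 2020.

\bibitem[BMPR16]{BMPR}
R.~Baleshzar, M.~Murzabulatov, R.~K.~S. Pallavoor, and S.~Raskhodnikova.
Testing unateness of real-valued functions. arXiv:1608.07652, 2016.

\bibitem[CCC+25]{CCCPS}
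M.~Chen, X.~Chen, H.~Cui, W.~Pires, and J.~Stockwell.
Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries.
arXiv:2511.04558, 2025.

\bibitem[CS19]{CS19}
D.~Chakrabarty and C.~Seshadhri.
Adaptive Boolean monotonicity testing in total influence time.
In \emph{ITCS}, 2019. arXiv:1801.02816.

\bibitem[CW19]{CW19}
X.~Chen and E.~Waingarten.
Testing unateness nearly optimally. In \emph{STOC}, 2019. arXiv:1904.05309.

\bibitem[CWX17a]{CWX17a}
X.~Chen, E.~Waingarten, and J.~Xie.
Beyond Talagrand functions: New lower bounds for testing monotonicity and unateness.
In \emph{STOC}, 2017. arXiv:1702.06997.

\bibitem[CWX17b]{CWX17b}
X.~Chen, E.~Waingarten, and J.~Xie.
Boolean unateness testing with $\widetilde O(n^{3/4})$ adaptive queries.
In \emph{FOCS}, 2017. arXiv:1708.05786.

\bibitem[GGL+00]{GGLRS}
O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky.
Testing monotonicity. \emph{Combinatorica}, 20(3):301--337, 2000.

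\bibitem[KMS18]{KMS}
S.~Khot, D.~Minzer, and M.~Safra.
On monotonicity testing and Boolean isoperimetric-type theorems.
\emph{SIAM Journal on Computing}, 47(6):2238--2276, 2018.

\bibitem[KS16]{KS16}
S.~Khot and I.~Shinkar.
An $\widetilde O(n)$ queries adaptive tester for unateness.
In \emph{RANDOM}, 2016. arXiv:1608.02451.

\bibitem[PRW22]{PRW}
R.~K.~S. Pallavoor, S.~Raskhodnikova, and E.~Waingarten.
Approximating the distance to monotonicity of Boolean functions.
\emph{Random Structures \& Algorithms}, 60(2):233--260, 2022. arXiv:1911.06924.

\bibitem[Tal96]{Tal96}
M.~Talagrand.
How much are increasing sets positively correlated?
\emph{Combinatorica}, 16(2):243--258, 1996.

\end{thebibliography}

\end{document}
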